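\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Mp}{\mathfrak{M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
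\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\osc}{osc}

\title[Galois sections of moduli spaces of curves]{On rational points and Galois sections of moduli spaces of curves, via $\SO(3)$ quantum representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Mp_g$ be the orbifold obtained from the moduli space of stable curves of genus $g$ by extracting $p$-th roots along the boundary. For every $g\geq 3$ and every prime $p$ larger than an absolute constant, we prove Lang's conjecture for $\Mp_g$: outside a fixed proper closed subset, it has finitely many integral points over every number field. We deduce this from a stronger finiteness theorem for the locally geometric sections of the fundamental group of $\Mp_g$. The latter is predicted by Grothendieck's anabelian conjectures together with Lang's, and it extends a theorem of Betts and Stix from curves to moduli spaces of curves.

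The proof attaches Galois representations to the $\SO(3)$ quantum representations of mapping class groups, and computes their Hodge--Tate weights from the fusion rules.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Moduli spaces of curves and their rational points}

Let $K$ be a number field and $S$ a finite set of places. By Faltings' theorem, only finitely many curves of genus $g\geq 2$ over $K$ have good reduction outside $S$. This hypothesis can be relaxed. At a place of stable reduction, each node has a local equation $xy=\pi^m$, and $m$ is called its \emph{thickness}. One may allow bad reduction at any place, and only ask that the thicknesses outside $S$ be multiples of a fixed prime $p$. For elliptic curves and $p\geq 7$, finiteness of the set of $j$-invariants is then the case $(2,3,p)$ of the theorem of Darmon and Granville \cite{DG}.

In genus $g$, such curves are $S$-integral points of a smooth proper stack $\Mp_g$, obtained from the stack of stable curves by taking a $p$-th root of each local branch of the boundary. Its coarse space is $\Mb_g$, and its canonical class $13\lambda-(1+\frac1p)\delta$ is ample for $p\geq 7$. Lang's conjecture therefore predicts that its integral points are finite outside a proper closed subset independent of $K$ and $S$. Consequences of Lang's conjecture for moduli spaces with level structure were drawn by Abramovich and V\'arilly-Alvarado \cite{AV}, and Ellenberg, Lawrence and Venkatesh \cite{ELV} proved that integral points on many moduli spaces are sparse. Our main result has the following consequence.

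\begin{corollary}[of Theorem \ref{thm:main}]\label{cor:lang}
There is an absolute constant $p_0$ such that, for every prime $p\geq p_0$ and every $g\geq 3$, some closed subset $Z\subsetneq\Mb_g$ has the following property. For any $K$ and $S$, only finitely many points of $\Mb_g\setminus Z$ represent curves over $K$ whose reduction outside $S$ is stable with all thicknesses divisible by $p$.
\end{corollary}

On 7 December 2026, Alp\"oge announced a proof of Vojta's conjecture, and hence of the Bombieri--Lang conjecture (see the account in \cite{SU}). This would give the Zariski non-density contained in Corollary \ref{cor:lang}, for all $p\geq 7$. We do not use it. Our main theorem is outside the scope of those conjectures, because it concerns $\ell$-adic points which are not known to be algebraic.

\subsection{Finiteness for Galois sections}

Assume that $S$ contains the places above $p$. Let $\Sel(\Mp_g,K,S)$ be the set of families $(x_v)$, indexed by the finite places of $K$, such that:
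\begin{itemize}
\item $x_v\in\Mp_g(K_v)$, and $x_v$ is integral for $v\notin S$;
\item there is a section $s$ of $\pi_1(\Mp_{g,K})\to G_K$ whose restriction to each $G_{K_v}$ is conjugate to the section defined by $x_v$.
\end{itemize}
This set contains the $S$-integral points. For varieties, it is the locus cut out by the finite descent obstruction \cite{HS}. Grothendieck expected moduli spaces of curves to be anabelian, so that sections should come from rational points. If so, these families should obey the finiteness in Lang's conjecture. For a projective hyperbolic curve over a number field with no CM subfield, Betts and Stix \cite{BS} proved that the analogous set has finite image at every finite place. We are not aware of such a result for moduli spaces of curves of genus $g\geq3$.

\begin{theorem}\label{thm:main}
There is an absolute constant $p_0$ such that, for every prime $p\geq p_0$ and every $g\geq 3$, some closed subset $Z\subsetneq \Mb_g$ defined over $\Q$ has the following property. Let $K$ and $S$ be as above, and let $\ell$ be a prime with $[\Q_\ell(\mu_p):\Q_\ell]\geq(\log p)^7$, for instance $\ell=p$. Then there are finite sets $F_v\subset\Mb_g(K_v)$, for $v\mid\ell$, such that for any $x\in\Sel(\Mp_g,K,S)$ the image of $x_v$ in $\Mb_g$ lies in $F_v\cup Z$
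\begin{enumerate}
\item for at least one place $v\mid\ell$;
\item for every place $v\mid\ell$, if $K$ has no CM subfield and $K\cap\Q(\mu_p)=\Q$.
\end{enumerate}
\end{theorem}

Let us stress what is not proved. We do not show that the $x_v$ are rational, we do not determine $Z$, and we have not computed $p_0$.

The $\SO(3)$ quantum representation $\rho_g$ at level $p$ sends Dehn twists to elements of order $p$, so it defines a local system on $\Mp_g$. Detcherry, Godfard and Santharoubane \cite{DGS} recently gave a new proof of its density, due for closed surfaces to Larsen and Wang \cite{LW}. Our starting point is the idea of their proof. The twists along a pants decomposition separate the vectors of the TQFT basis, and every piece of every fusion decomposition is irreducible. Hence a structure compatible with the mapping class group is diagonal in that basis, and it can be analyzed one subsurface at a time, using a permissive color to decouple the subsurfaces.

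In \cite{DGS} this is applied to a tensor decomposition and to a maximal torus. We apply it to the action of the Galois group. Each coloring then acquires a Hodge--Tate weight. We show that this weight is a sum of contributions from the pairs of pants, and we compute it (Proposition \ref{prop:formula}). Hodge numbers of the complex local systems were computed by other means in \cite{BFM,GodH}. We do not use those computations, nor do we need $\rho_g$ to be of geometric origin.

These weights are then fed into the method of Lawrence and Venkatesh \cite{LV}. The use of many embeddings to outweigh the centralizer of Frobenius, and the treatment of reducible representations, are adapted from \cite{LV} and from Lawrence and Sawin \cite{LS}. The extension to sections and to places of bad reduction follows \cite{BS}. The idea that makes $Z$ independent of $K$ is due to Baldi, Klingler and Ullmo \cite{BKU2}.

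\subsection{Applications}

Besides Corollary \ref{cor:lang}, we obtain a statement at every finite place for the stack $\mathcal M_g$ of smooth curves. The set $\Sel(\mathcal M_g,K,S)$ is defined as above, for any finite $S$.

\begin{corollary}\label{cor:smooth}
Let $g\geq 3$ and let $K$ be a number field with no CM subfield. For any $S$ and any finite place $v$, the image of $\Sel(\mathcal M_g,K,S)$ in $M_g(K_v)$ is not Zariski dense.
\end{corollary}

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects results that we quote. In Section \ref{sec:galois} we construct the Galois action and the weights of colorings. These weights are computed in Section \ref{sec:weights}. Section \ref{sec:monodromy} contains the construction of $Z$ and the monodromy statements. Theorem \ref{thm:main} is proved in Section \ref{sec:end}, and its corollaries in Section \ref{sec:applications}.

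\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is a large prime, and the constants implicit in $\ll$, $\gg$ and $O$ are absolute. We fix a prime $\ell$, possibly equal to $p$, and an isomorphism $\Ql\simeq\C$. We view $\Qb$ as a subfield of both.

\subsection{Quantum representations}

Let $\Lambda=\{0,2,\dots,p-3\}$. A triple $(a,b,c)\in\Lambda^3$ is \emph{admissible} if $|a-b|\leq c\leq a+b$ and $a+b+c\leq 2p-4$. Fix a primitive $p$-th root of unity $\zeta\in\Ql$. A surface of genus $h$ with $n$ boundary components colored by $\ul\in\Lambda^n$ has a TQFT space $V_{h,\ul}$, which carries a projective representation $\rho_{h,\ul}$ of $\PMod(\Sigma_{h,n})$ \cite{BHMV}. We omit $\ul$ when $n=0$. We use the following facts, for which see \cite[\S2]{DGS}.

\begin{enumerate}
\item[(Q1)] A pants decomposition gives a basis of $V_{h,\ul}$ indexed by its admissible colorings. The twist along a curve colored by $c$ acts by $\zeta^{c(c+2)}$, and these scalars are pairwise distinct. Cutting along curves gives the fusion decomposition, which is compatible with the mapping class groups of the pieces. A boundary component colored by $0$ may be forgotten.
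\item[(Q2)] The representation $\rho_{h,\ul}$ is defined over $\Z[\zeta]$ \cite{GM}.
\item[(Q3)] Every non-zero $V_{h,\ul}$ is irreducible \cite[Theorem 3.1]{DGS}. For $g\geq3$, the image of $\rho_g$ is Zariski dense in $\PGL(V_g)$ \cite[Theorem 1.2]{DGS}, \cite{LW}.
\item[(Q4)] There is a \emph{permissive} color $i_0\in\{\frac{p-3}2,\frac{p-1}2\}$, for which $(i_0,i_0,c)$ is admissible for all $c\in\Lambda$. In particular $V_{h,\ul}\neq0$ when $h\geq1$.
\item[(Q5)] We have $\dim V_{1,(c)}=\frac{p-1-c}2$, and $\rho_{1,(0)}$ has finite image \cite{Gil}.
\end{enumerate}

\subsection{Twisted curves}

Let $\Mp_{h,n}$ be the stack of $n$-pointed stable curves of genus $h$ with a $p$-th root extracted along each local branch of the boundary \cite{Chi}. It is smooth and proper over $\Z[1/p]$. The fundamental group of $\Mp_{h,n}(\C)$ is the quotient of $\PMod(\Sigma_{h,n})$ by the $p$-th powers of Dehn twists. By (Q1) and (Q2), the conjugation action on $\End(V_{h,\ul})$ defines an \'etale local system of $\Ql$-algebras $\A_{h,\ul}$ on $\Mp_{h,n,\Qb}$.

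\subsection{De Rham local systems}\label{sec:padic}

Let $k/\Q_\ell$ be finite, and let $V$ be a $\Ql$-local system on a smooth geometrically connected $k$-variety $Y$. For an embedding $\tau\colon k\to\Ql$ over $\Q_\ell$, write $Y^\tau$ and $V^\tau$ for the base changes.

\begin{enumerate}
\item[(H1)] (Liu--Zhu \cite{LZ}.) If $V$ is de Rham at one closed point, it is de Rham. It then defines a filtered flat bundle $D_\tau(V)$ on $(Y^\tau)^{\mathrm{an}}$, compatibly with tensor products and pullbacks. We call the jumps of the filtration the \emph{$\tau$-weights} of $V$. They are the same at all points.
\item[(H2)] (Scholze \cite[Theorem 8.4]{Sch}.) If $Y$ is proper and $V$ is de Rham, then the space of horizontal sections of $D_\tau(V)$ has the same dimension as $H^0(Y_{\bar k},V)$.
\item[(H3)] (Petrov \cite[Theorem 1]{Pet}.) If $V$ is geometrically irreducible, then $V\otimes\chi$ is de Rham for some character $\chi$ of $G_k$.
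\item[(H4)] (Shimizu \cite{Shi}; see also \cite[\S3]{BS}.) Let $V$ be de Rham and $y_0\in Y(k)$. There are a closed polydisc $\mathbb D$ around $y_0$, on which the connection is trivial, and a finite extension $k'/k$ with the following property. The fibers $V_y$, $y\in\mathbb D(k)$, are semistable over $k'$, and parallel transport between them is induced by isomorphisms of their $\varphi$-modules $D_{\mathrm{st},k'}(V_y)$.
\end{enumerate}

Let us spell out how (H4) will be used. Let $R$ be a representation of $G_k$ which is semistable over $k'$. Then $D_{\mathrm{st},k'}(R)$ is a sum of $\Ql$-vector spaces indexed by the embeddings of the maximal unramified subfield of $k'$. Frobenius permutes these transitively, and each $D_\tau(R)$ is naturally isomorphic to one of them. Fixed powers of Frobenius thus identify all the $D_\tau(R)$ with a single space $D(R)$. We get an exact functor
\[R\longmapsto \bigl(D(R),(\mathrm{Fil}_\tau)_\tau\bigr)\]
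to vector spaces equipped with a family of filtrations. By (H4), it sends $V_y$, for $y\in\mathbb D(k)$, to $(D,(\Phi_\tau(\tau y))_\tau)$. Here $D=D(V_{y_0})$, and the \emph{period map} $\Phi_\tau$ is the analytic map from $\mathbb D^\tau$ to a flag variety of $D$ obtained by parallel transport of the filtration.

\section{The Galois action on quantum representations}\label{sec:galois}

\subsection{Descent to a number field}

A \emph{model} of $\A_{h,\ul}$ is a descent, as a local system of algebras, to $\Mp_{h,n,K_0}$ for some number field $K_0\subset\Qb$. By (Q3), the centralizer of $\rho_{h,\ul}$ in $\PGL(V_{h,\ul})$ is finite. Two models differ by a continuous cocycle with values in this group, so \emph{any two models agree over a finite extension}. We enlarge $K_0$ freely, and assume that it contains $\mu_p$.

\begin{lemma}\label{lem:cover}
Let $g\geq3$ and $d=\dim V_g$, and assume that $\A_g$ has a model. After enlarging $K_0$, there are a finite \'etale Galois cover $X\to\Mp_{g,K_0}$ and a local system $\LL$ on $X$ such that:
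\begin{enumerate}
\item $X$ is a smooth projective geometrically connected variety;
\item $\End\LL=\A_g|_X$, and the monodromy group of $\LL$ is a torsion-free pro-$\ell$ subgroup of $\SL_d(\Ql)$;
\item $\LL$ extends to a smooth projective model of $X$ away from finitely many places, on which it is pure of weight $0$.
\end{enumerate}
Moreover, $\A_g$ is de Rham at all places above $\ell$.
\end{lemma}

\begin{proof}
The image $\Pi$ of $\pi_1(\Mp_{g,K_0})$ in $\PGL_d(\Ql)$ is compact. It has an open normal torsion-free pro-$\ell$ subgroup $\Pi'$ which lifts isomorphically to $\SL_d(\Ql)$. Let $X$ be a geometric component of the cover defined by $\Pi/\Pi'$ and by the action on $H_1(\Sigma_g,\F_p)$. This gives (2).

For (1), we must check that $X$ has trivial stabilizers. An element of a stabilizer is represented by a mapping class which is periodic modulo the twists along a multicurve and trivial on $H_1(\Sigma_g,\F_p)$. Such a class is a multitwist \cite[Corollary 1.8]{Iva}. Its image under $\rho_g$ has finite order, hence is trivial. Complete the multicurve to a pants decomposition and color all curves by $i_0$. Changing any one color to $i_0+2$ gives another admissible coloring. By (Q1), all exponents of the multitwist are multiples of $p$, as needed (compare \cite[Lemma 6.7]{DGS}).

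For (3), we may assume that $X(K_0)\neq\varnothing$. At a place of good reduction not above $\ell$, inertia acts trivially on the geometric pro-$\ell$ fundamental group. By Schur's lemma and torsion-freeness, it acts trivially on $\LL$. So $\LL$ extends. On each special fiber it is geometrically irreducible with trivial determinant, hence pure of weight $0$ by Lafforgue's theorem \cite[VII.6--7]{Laf}. The last assertion follows from (H3).
\end{proof}

\begin{proposition}\label{prop:model}
Every non-zero $\A_{h,\ul}$ has a model, and this model is de Rham.
\end{proposition}

\begin{proof}
Suppose first that the surface is closed of genus $g\geq7$. Godfard \cite[Theorem 3.1]{GodR} proved that $H^1(\Mod(\Sigma_g),\mathrm{ad}\,\rho_g)=0$. We follow Simpson \cite[Theorem 4]{Sim}. The conjugates of $\rho_g$ under the outer action of $G_\Q$ on the profinite mapping class group are again Zariski dense and rigid. So they fall into finitely many conjugacy classes, and an open subgroup of $G_\Q$ fixes the class of $\rho_g$. As the centralizer is trivial, the conjugating elements are unique, and they define a model. It is de Rham by Lemma \ref{lem:cover}.

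Models pass to subsurfaces in the following way. Cut a colored surface $\Sigma$ along a multicurve $A$, so that one piece $\Sigma'$ has type $(h',n')$ and all others are pairs of pants. The corresponding boundary stratum gives a $\mu_p^A$-gerbe over $\Mp_{h',n'}$ with a morphism to $\Mp_{h,n}$, both defined over $\Q$. The group $\mu_p^A$ acts on the pullback of $\A_{h,\ul}$ through conjugation by the twists along $A$. By (Q1), the invariant subalgebra is
\begin{equation}\label{eq:restriction}
\bigoplus_c\End V(\Sigma',c),
\end{equation}
where $c$ runs over the colorings of $A$ which occur. It descends to $\Mp_{h',n'}$. Its central idempotents are fixed by an open subgroup of the Galois group. Hence a de Rham model for $\Sigma$ gives one for each summand.

If $n\geq1$, glue a surface of genus $7$ to each boundary component. By (Q4), $\A_{h,\ul}$ is then a summand of \eqref{eq:restriction} for a closed surface of genus at least $7$. If $n=0$, the model of $\A_{h,(0)}$ descends along the map forgetting the marked point, because the point-pushing subgroup acts trivially.
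\end{proof}

\subsection{The weight of a coloring}

Fix an embedding $\tau\colon\Qb\to\Ql$. By Proposition \ref{prop:model} and (H1), applied on \'etale charts, the $\tau$-weights of $\A_{h,\ul}$ are well defined.

\begin{proposition}\label{prop:locality}
To each pants decomposition $P$ of a colored surface $\Sigma$ one can attach an integer-valued function $w_P$ on its admissible colorings, defined up to an additive constant and invariant under homeomorphisms, such that:
\begin{enumerate}
\item the $\tau$-weights of $\A_{h,\ul}$ are the differences $w_P(c)-w_P(c')$;
\item \emph{(locality)} if $\Sigma'$ is a piece of $\Sigma$ cut along some curves of $P$, and all colors except those in the interior of $\Sigma'$ are frozen, then $w_P$ restricts to the function attached to $\Sigma'$;
\item $w_P$ is constant if $\rho_{h,\ul}$ has finite image.
\end{enumerate}
\end{proposition}

\begin{proof}
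Consider the fiber of $\A_{h,\ul}$ at the point where all the curves of $P$ are pinched. As in \eqref{eq:restriction}, the projectors onto the basis lines $V_c$ are fixed by an open subgroup of the Galois group. This subgroup acts on $\Hom(V_{c'},V_c)$ by a character $\chi_{c,c'}$, and $\chi_{c,c'}\chi_{c',c''}=\chi_{c,c''}$. So the $\tau$-weight of $\chi_{c,c'}$ has the form $w_P(c)-w_P(c')$, which gives (1).

The model of a summand of \eqref{eq:restriction} agrees with any other model over a finite extension. This gives (2). It also gives invariance under homeomorphisms, as permutations of the marked points are defined over $\Q$. Finally, a finite irreducible subgroup of $\PGL(V_{h,\ul})$ has finite normalizer. So in (3) the arithmetic monodromy is finite, and the weights vanish.
\end{proof}

\section{Computation of the Hodge--Tate weights}\label{sec:weights}

Put $\xi=\zeta^4$. For an embedding $\tau$ into $\Ql$ of a field containing $\Q(\mu_p)$, define $u=u(\tau)\in\F_p^\times$ by $\tau(e^{2\pi i/p})^{u}=\xi$. The aim of this section is to prove the following.

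\begin{theorem}\label{thm:weights}
There is a set of \emph{good} residues in $\F_p^\times$, stable under $u\mapsto-u$ and containing at least half of $\F_p^\times$, with the following property. Let $g\geq3$, and let $\Delta$ be uniformly distributed among the $d^2$ $\tau$-weights of $\A_g$. Then:
\begin{enumerate}
\item $\Delta$ is identically zero if and only if $u(\tau)=\pm1$;
\item if $u(\tau)$ is good, then $\E|\Delta|\gg\sqrt g$ and $\E\Delta^2\ll g(\log p)^6$.
\end{enumerate}
\end{theorem}

We describe pants decompositions by their dual graphs. We write $\osc$ for the difference between the maximum and the minimum of a function. By Proposition \ref{prop:locality}(1), $\osc w_P$ does not depend on $P$. Let $\Omega$ be its maximum over all colored four-holed spheres.

\subsection{Additivity}

Let $\beta(e)$ be the function $w$ of the four-holed sphere with all boundary colors $i_0$ and inner color $e$. Let $\alpha(a,b,c)$ be the function $w$ of the six-holed sphere with all boundary colors $i_0$, for the tree whose three inner edges, colored $a,b,c$, meet at a vertex. By (Q4), $\beta$ is defined on all of $\Lambda$, and $\alpha$ on all admissible triples. By invariance under homeomorphisms, $\alpha$ is symmetric.

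\begin{lemma}\label{lem:additive}
We have $\osc\beta\leq\Omega$ and $\osc\alpha\leq6\Omega$. For a colored surface of genus $0$ with dual tree $T$,
\[w_T(c)=\sum_{v\text{ trivalent}}\alpha(c_v)-\sum_{e\text{ inner}}\beta(c_e)+\mathrm{const},\]
where $c_v$ is the triple of colors at $v$.
\end{lemma}

\begin{proof}
The bound on $\beta$ is clear. To bound $\osc\alpha$, use instead the tree whose three inner edges form a path. One can change the two extreme colors, and then the middle one, to $i_0$ while remaining admissible. By locality, each of these three moves changes $w$ by at most $\Omega$.

Let $\hat T$ be obtained from $T$ by attaching two legs colored $i_0$ at the end of each leg. The admissible colorings of $\hat T$ are those of all edges of $T$, legs included. By locality, it suffices to prove that $w_{\hat T}$ is given by the stated sum. If $T$ has one trivalent vertex, this is the definition of $\alpha$. Otherwise, cut $T$ at an inner edge $e$ into $T_1$ and $T_2$, and set
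\[F(c)=w_{\hat T}(c)-w_{\hat T_1}(c|_{T_1})-w_{\hat T_2}(c|_{T_2})+\beta(c_e).\]
Freeze the colors of $T_2$, including $c_e$. By locality, $w_{\hat T}$ and $w_{\hat T_1}$ vary in the same way with the remaining colors, so $F$ does not depend on them. By symmetry, $F$ depends only on $c_e$. Now give all other edges the color $i_0$. By locality again, each of the four functions in $F$ equals $\beta(c_e)$ up to a constant. So $F$ is constant, and we conclude by induction.
\end{proof}

For the closed surface of genus $g\geq3$, we use the following graph, and denote an edge and its color by the same letter. It has a path with edges $e_1,\dots,e_{g-1}$. For $2\leq i\leq g-1$, a stem $s_i$ is attached between $e_{i-1}$ and $e_i$. We put $s_1=e_1$ and $s_g=e_{g-1}$. Finally, a loop $a_i$ is attached at the free end of each $s_i$.

\begin{corollary}\label{cor:closed}
For this graph,
\[w(c)=\sum_v\alpha(c_v)-\sum_{e\text{ not a loop}}\beta(c_e)-\sum_{i=1}^g\alpha(a_i,a_i,0)+\mathrm{const}.\]
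\end{corollary}

\begin{proof}
Cut along the $g$ loops. By locality and Lemma \ref{lem:additive}, the difference of the two sides depends only on $a_1,\dots,a_g$. Give all other edges the color $0$. The right-hand side is then independent of the $a_i$. So is the left-hand side, by locality for one-holed tori, (Q5) and Proposition \ref{prop:locality}(3).
\end{proof}

\subsection{Four-holed spheres}

For $x\in\Z$, let $\psi(x)=\{ux/p\}-\frac12$ if $p\nmid x$, and $\psi(x)=0$ otherwise. This function is odd. For $a,b\in\Lambda$, set
\[\phi_{a,b}(x)=\psi\bigl(x+\tfrac{a+b}2+1\bigr)+\psi\bigl(x-\tfrac{a+b}2-1\bigr)+\psi\bigl(x+\tfrac{a-b}2\bigr)+\psi\bigl(x-\tfrac{a-b}2\bigr).\]
The next formula holds up to one overall sign, which depends only on conventions and plays no role.

\begin{proposition}\label{prop:formula}
Consider a four-holed sphere whose inner curve separates the colors $a,b$ from the colors $a',b'$. Assume that $e$ and $e+2$ are both admissible inner colors, and put $x=\frac e2+1$. Then
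\begin{equation}\label{eq:increment}
w(e+2)-w(e)=\phi_{a,b}(x)+\phi_{a',b'}(x)-\psi(2x-1)-2\psi(2x)-\psi(2x+1).
\end{equation}
\end{proposition}

\begin{proof}
Denote the left-hand side by $\partial(\omega,\omega')$, where $\omega=(a,b)$ and $\omega'=(a',b')$. The pair $\omega_*=(p-3,p-3-e)$ is admissible with exactly the two colors $e$ and $e+2$. By Lemma \ref{lem:additive},
\[\partial(\omega,\omega')=\partial(\omega,\omega_*)+\partial(\omega',\omega_*)-\partial(\omega_*,\omega_*).\]
Since $\phi_{\omega_*}(x)=\psi(2x-1)+\psi(2x+1)$, it suffices to show that
\begin{equation}\label{eq:ranktwo}
\partial(\omega,\omega_*)=\phi_{a,b}(x)-2\psi(2x).
\end{equation}

The local system with colors $(\omega,\omega_*)$ has rank $2$ on $\mathbb P^1\setminus\{0,1,\infty\}$. By (Q1), the ratio of the twist eigenvalues of the colors $c+2$ and $c$ is $\xi^{c+2}$. The inner colors for the other two pants decompositions are $p-3-a,\,p-1-a$ and $p-3-b,\,p-1-b$. So the ratios of eigenvalues at the three punctures are $\xi^{2x}$, $\xi^{-(a+1)}$ and $\xi^{-(b+1)}$. Set
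\[m_1=x-\tfrac{a-b}2,\quad m_2=x+\tfrac{a-b}2,\quad m_3=\tfrac{a+b}2+1-x,\quad m_4=-\tfrac{a+b}2-1-x.\]
These integers have sum zero. By admissibility,
\begin{equation}\label{eq:signs}
1\leq m_1,\,m_2,\,m_3,\,-m_4\leq p-1.
\end{equation}

Consider the curves $C_t\colon y^p=z^{m_1}(z-t)^{m_2}(z-1)^{m_3}$. Let $\mathcal H$ be the eigenspace of $H^1(C_t,\Ql)$ on which the standard generator of the deck group acts by $\xi$. This is a hypergeometric local system of rank $2$ \cite{DM}. Its local eigenvalues are $p$-th roots of unity. Up to inversion, their ratios are $\xi^{m_1+m_2}$, $\xi^{m_2+m_3}$ and $\xi^{m_2+m_4}$, which are the three ratios above.

For both local systems, rescale the three local monodromies by $p$-th roots of unity so that they lie in $\SL_2$. Their product is a scalar $p$-th root of unity of determinant $1$, hence is $1$; on the quantum side this uses the lantern relation. An irreducible triple in $\SL_2$ with product $1$ is determined by its three traces. Therefore $\End\mathcal H$ is a model of the quantum local system.

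At $t=0$, the stable limit of $C_t$ consists of two cyclic covers of the line meeting at one point. Their exponents are $(m_1,m_2,-2x)$ and $(2x,m_3,m_4)$. Each contributes one eigenline of the local monodromy. The ratio of the first eigenvalue to the second is $\xi^{\pm2x}$, with a sign independent of the exponents. So the two lines correspond to the colors $e+2$ and $e$, in an order independent of $a$, $b$ and $e$. By the Chevalley--Weil formula, the eigenline of a cover with exponents $(k_1,k_2,k_3)$ has $\tau$-weight $\frac12\pm(\psi(k_1)+\psi(k_2)+\psi(k_3))$, again with a universal sign. Subtracting the two weights gives \eqref{eq:ranktwo}.
\end{proof}

Write $\|t\|$ for the distance from $t$ to $\Z$. We will use twice the following elementary observation, for $x$ and $y$ with $x$, $x+y$ and $x-y$ prime to $p$:
\begin{itemize}
\item[$(*)$] for fixed $x$, the sum $\psi(x+y)+\psi(x-y)$ takes one value when $\|uy/p\|<\|ux/p\|$, and a different value when $\|uy/p\|>\|ux/p\|$.
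\end{itemize}

\begin{corollary}\label{cor:infinite}
The representation $\rho_{1,(2)}$ has infinite image.
\end{corollary}

\begin{proof}
By locality and Corollary \ref{cor:closed}, its function $w$ is $a\mapsto\alpha(a,a,2)-\alpha(a,a,0)$, for $a\in\Lambda\setminus\{0\}$. By Lemma \ref{lem:additive} and \eqref{eq:increment}, this is $\psi(1+y)+\psi(1-y)$ plus a constant, where $y=a+1$. Here $\pm y$ runs over all residues other than $0,\pm1$. If $u(\tau)=2$, this function is not constant by $(*)$. We conclude by Proposition \ref{prop:locality}(3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}

\begin{proof}[Proof of (1)]
If $u=1$, then $\psi(k)=\frac kp-\frac12\operatorname{sgn}k$ for $0<|k|<p$. By \eqref{eq:signs}, $\phi_{a,b}(x)=\frac{4x}p-1$, so \eqref{eq:increment} vanishes. The case $u=-1$ differs by a sign. Thus $\Omega=0$, and $w$ is constant by Corollary \ref{cor:closed}.

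If $u\neq\pm1$, choose $2x\in\{2,4,\dots,p-3\}$ with $2xu\equiv\pm1\pmod p$. Then
\[\partial(\omega_*,\omega_*)=\psi(2x-1)-2\psi(2x)+\psi(2x+1)=\pm1.\]
This colored four-holed sphere occurs in $\Sigma_g$, with complement a connected surface of genus $g-3$ carrying the same four colors. By locality, $\A_g$ has a non-zero weight.
\end{proof}

For (2), let $\delta(u)$ be the maximum of
\[\Bigl|\,\#\{x\in I\mid ux\in J\}-|I||J|/p\,\Bigr|\]
over all sets $I$ and $J$ of consecutive residues modulo $p$. Fourier expansion gives
\[\delta(u)\leq\frac1{4p}\sum_{k=1}^{p-1}\|k/p\|^{-1}\|uk/p\|^{-1}.\]
So the mean of $\delta$ is $O((\log p)^2)$. We call $u$ \emph{good} if $\delta(u)$ and $\delta(2u)$ are at most $(\log p)^3$. This condition is invariant under $u\mapsto -u$, and it fails for $O(p/\log p)$ residues.

\begin{proof}[Proof of (2)]
Let $u$ be good. The sum of $\psi$ over an interval is at most $\delta(u)+1$ in absolute value. Summing \eqref{eq:increment} over an interval of values of $x$ produces ten such sums. Hence $\Omega\ll(\log p)^3$.

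Let $c$ be a uniformly random admissible coloring of the graph of Corollary \ref{cor:closed}, and put $e_0=e_g=0$. We have $\Delta=w(c)-w(c')$, where $c'$ is an independent copy of $c$. Let $B=\Lambda\cap[2p/5,3p/5]$.

\begin{claim}
The colors $e_1,\dots,e_{g-1}$ form a Markov chain. Given $e_{i-1}$, each element of $B$ is the value of $e_i$ with probability $\gg1/p$.
\end{claim}

Indeed, let $H(e,e')=\dim V_{1,(e,e')}$. Summing (Q5) over the colors admissible with $(e,e')$ gives
\[H(e,e')=\tfrac12\min\bigl((e+1)(p-1-e'),\ (e'+1)(p-1-e)\bigr).\]
The probability of $(e_1,\dots,e_{g-1})$ is proportional to $\prod_{i=1}^gH(e_{i-1},e_i)$. So the transition probability from $e_{i-1}=e$ to $e_i=e'$ is proportional to $H(e,e')\,H^{g-i}(e',0)$, where $H^{g-i}$ is a matrix power. Both factors are positive concave functions of $e'\in\Lambda$. On $B$, each is therefore at least a third of its maximum. This proves the claim.

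\textbf{Upper bound.} By Corollary \ref{cor:closed}, $w=\sum_{i=1}^gf_i$, where $f_i$ depends only on $(e_{i-1},s_i,a_i,e_i)$ and $\osc f_i\ll\Omega$. Given the $e_i$, the pairs $(s_i,a_i)$ are independent. By the claim, two copies of the chain can be coupled so that at each step they meet with probability at least an absolute constant $\varepsilon>0$. Hence $|\mathrm{Cov}(f_i,f_j)|\ll\Omega^2(1-\varepsilon)^{|i-j|}$, and
\[\E\Delta^2=2\,\mathrm{Var}(w)\ll g\Omega^2\ll g(\log p)^6.\]

\textbf{Lower bound.} Fix $2\leq i\leq g-1$. Call $c$ a \emph{jump at $i$} if replacing $s_i$ by $s_i+2$ is admissible and changes $w$. We first show that this event has probability $\gg1$. Any $(e_{i-1},s_i,a_i,e_i)\in B^4$ is admissible, and remains so when $s_i$ is increased by $2$. By the claim and the bound $H\leq p^2$, each such quadruple has probability $\gg p^{-4}$. The increment of $w$ is given by \eqref{eq:increment} with $x=s_i/2+1$. It depends on $a_i$ only through $\psi(x+y)+\psi(x-y)$, where $y=a_i+1$.

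As $\delta(u)\leq(\log p)^3$, we have $\frac18\leq\|ux/p\|\leq\frac38$ for at least a third of the $s_i\in B$. As $\delta(2u)\leq(\log p)^3$, for such an $s_i$ each of the two cases of $(*)$ occurs for at least a fifth of the $a_i\in B$. The increment is non-zero in at least one of these cases. So a jump at $i$ has probability $\gg1$.

Now let $c''$ be obtained from $c$ by resampling $s_2,\dots,s_{g-1}$ given all other colors. Given these, the stems are independent, and each is uniform on an interval of $\Lambda$. So $w(c)-w(c'')=\sum_iY_i$, where the $Y_i$ are conditionally independent, symmetric and integer-valued. Suppose that the interval for $s_i$ has $L$ elements, of which $k$ are jumps. Then every level set of $w$ in it misses at least $k/2$ elements, so $Y_i\neq0$ with conditional probability at least $k/(2L)$. Hence $\E|Y_i|\gg1$. By Khintchine's inequality and the Cauchy--Schwarz inequality,
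\[\E\Bigl|\sum_iY_i\Bigr|\gg\E\Bigl(\sum_iY_i^2\Bigr)^{1/2}\geq\frac1{\sqrt{g-2}}\sum_i\E|Y_i|\gg\sqrt g.\]
Finally, $c''$ is also uniform, so $\E|w(c)-w(c'')|\leq2\,\E|\Delta|$ by the triangle inequality.
\end{proof}

\section{Monodromy on subvarieties}\label{sec:monodromy}

From now on $g\geq3$ is fixed, and $K_0$, $X$, $\LL$ and $d$ are as in Lemma \ref{lem:cover}. By the monodromy of a local system on a subvariety, we mean its geometric monodromy on a resolution.

\subsection{The exceptional locus}

\begin{proposition}\label{prop:Z}
There is a closed subset $Z\subsetneq\Mb_g$, defined over $\Q$ and depending only on $g$ and $p$, with the following property. Let $\tau$ be an embedding of $K_0$, and let $Y\subset X^\tau$ be an irreducible subvariety of positive dimension whose image is not contained in $Z$. Then the monodromy of $\LL^\tau$ on $Y$ is Zariski dense in $\SL_d$.
\end{proposition}

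\begin{proof}
Consider all irreducible subvarieties of $X_\C$ of positive dimension on which the monodromy is not dense. Let $Z_1\subset\Mb_{g,\C}$ be the Zariski closure of the union of their images. It depends neither on $\ell$ nor on the cover $X$. It is stable under $\mathrm{Aut}(\C/\Qb)$, hence defined over $\Qb$. We take for $Z$ the union of its Galois conjugates. It remains to show that $Z_1\neq\Mb_{g,\C}$.

Let $\mathbf G$ be the Zariski closure over $\Q$ of the image of $\rho_g$ in $\mathrm{Res}_{\Q(\zeta)/\Q}\PGL_d$. By (Q3) and Goursat's lemma, $\mathbf G_\C$ is a product of diagonally embedded copies of $\PGL_d$. The Galois group permutes them transitively, so $\mathbf G$ is adjoint and $\Q$-simple.

By Godfard \cite{GodH,GodS}, every Galois conjugate of every $\rho_{h,\ul}$ underlies a polarized complex variation of Hodge structure, on a gerbe over $\Mp_{h,n}$. The traceless endomorphisms then form a polarized real variation of weight $0$. These variations are the simple factors of $\mathrm{Lie}(\mathbf G)_{\mathbb R}$. So by (Q2), $\mathrm{Lie}(\mathbf G)$ underlies a polarizable integral variation on $X_\C$. As the bracket is a Hodge tensor, its generic Mumford--Tate group is $\mathbf G$.

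We claim that this variation has level at least $3$, that is, some Hodge type $(k,-k)$ with $k\geq3$ occurs. By Corollary \ref{cor:infinite} and (Q2), some Galois conjugate of $\rho_{1,(2)}$ is not unitary, and so has at least two Hodge types. For this conjugate, restrict $V_g$ to the stratum where three one-holed tori are pinched off. The restriction contains
\[V_{1,(2)}\boxtimes V_{1,(2)}\boxtimes V_{1,(2)}\boxtimes V_{g-3,(2,2,2)}\neq0\]
with multiplicity one. An irreducible local system carries at most one complex variation up to shift. Hence this summand carries the product variation, whose extreme Hodge degrees differ by at least $3$. The claim follows.

Baldi, Klingler and Ullmo \cite[Theorem 1.5]{BKU} proved the following. For a polarizable integral variation of level at least $3$ with simple adjoint generic Mumford--Tate group, the subvarieties which are not Hodge generic and have non-constant period map lie in a proper closed subset. Call this subset $X_1\subset X_\C$.

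The Griffiths line bundle of our variation is nef, and it is numerically non-trivial because the monodromy is infinite. It descends to a $\Q$-divisor on $\Mb_g$. A non-trivial nef divisor on $\Mb_g$ is big \cite[Theorem 0.9]{GKM}. So the curves with constant period map, on which this divisor has degree $0$, lie in a proper closed subset $X_2\subset X_\C$.

Let $Y$ be irreducible of positive dimension and not contained in $X_1\cup X_2$. Then $Y$ is Hodge generic and has infinite monodromy. By the normality theorem of Deligne and Andr\'e, its connected algebraic monodromy group is a non-trivial normal $\Q$-subgroup of $\mathbf G$, hence is $\mathbf G$. So $Z_1$ lies in the image of $X_1\cup X_2$.
\end{proof}

\subsection{Independence of conjugates}

\begin{proposition}\label{prop:independence}
Let $k$ be a finite extension of $\Q_\ell$ containing $K_0$. Let $I$ be a set of embeddings $k\to\Ql$ whose residues $u(\tau)$ are pairwise distinct up to sign. Let $T$ be a smooth connected projective variety over $\Ql$ with morphisms $q_\tau\colon T\to X^\tau$, for $\tau\in I$, such that each $q_\tau^*\LL^\tau$ has Zariski dense monodromy. Then the flat bundle $\bigoplus_{\tau\in I}q_\tau^*D_\tau(\A_g)$ has differential Galois group $\PGL_d^{\,I}$.
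\end{proposition}

\begin{proof}
As $X$ is projective, the flat bundles $D_\tau(\A_g)$ are algebraic. Through $\Ql\simeq\C$, the differential Galois groups are the Zariski closures of their complex monodromies. We do not identify these monodromies with quantum representations, but only compare invariants.

\begin{claim}[1]
The differential Galois group of $D_\tau(\A_g)$ on $X^\tau$ is $\PGL_d$.
\end{claim}

This flat bundle of algebras is equivariant under the deck group of $X\to\Mp_g$. So it defines a homomorphism $\Mod(\Sigma_g)\to\PGL_d(\C)$. Let $G$ be the Zariski closure of its image. We apply (H2) to the tensor powers of $\A_g$. By (Q3), $G$ and $\PGL_d$ then have the same invariants in every representation of $\PGL_d$. As $\Mod(\Sigma_g)$ is perfect, $G$ has no non-trivial character. By Chevalley's theorem, $G$ is then the stabilizer of a vector in some representation. So $G=\PGL_d$. As this group is connected, the same holds on the finite cover $X^\tau$.

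\begin{claim}[2]
The geometric monodromy of $\bigoplus_\tau q_\tau^*\A_g^\tau$ is Zariski dense in $\PGL_d^{\,I}$.
\end{claim}

Otherwise, by Goursat's lemma, the traceless parts of $q_\tau^*\A_g^\tau$ and $q_{\tau'}^*\A_g^{\tau'}$ are geometrically isomorphic for some $\tau\neq\tau'$. Spreading out $T\to X^\tau\times X^{\tau'}$ and specializing, we may assume that this morphism is defined over a number field. The two local systems are geometrically irreducible with trivial determinant, so they become isomorphic over a finite extension.

Comparing their weights at the embeddings of that field, we find that $\A_g$ has the same weights at $\sigma\tau|_{K_0}$ and at $\sigma\tau'|_{K_0}$, for every $\sigma\in\Gal(\Qb/\Q)$. Choose $\sigma$ with $u(\sigma\tau)=1$. By Theorem \ref{thm:weights}(1), we get $u(\sigma\tau')=\pm1$. Hence $u(\tau')=\pm u(\tau)$, a contradiction.

We can now conclude. By Claim (1), each $D_\tau(\A_g)$ is semisimple. Pullback between smooth projective varieties preserves semisimplicity \cite{Sim}. So the differential Galois group on $T$ is a reductive subgroup of $\PGL_d^{\,I}$. By (H2) and Claim (2), it has the same tensor invariants as $\PGL_d^{\,I}$. A reductive subgroup is determined by its tensor invariants, so the two groups are equal.
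\end{proof}

\section{End of the proof of Theorem \ref{thm:main}}\label{sec:end}

\subsection{A local finiteness theorem}

For a list $\mathbf R=(R_1,\dots,R_r)$ of representations of a group, we define the character
\[\kappa_{\mathbf R}=\det\bigoplus_{i<j}\Hom(R_j,R_i).\]
A representation has \emph{type $\mathbf R$} if it has an increasing filtration with successive quotients $R_1,\dots,R_r$.

\begin{theorem}\label{thm:local}
Let $k$ be a finite extension of $\Q_\ell$ containing $K_0$, and let $\mathbf R$ be a list of representations of $G_k$. Let $I$ be a set of $N\geq(\log p)^7/8$ embeddings $k\to\Ql$. Assume that the $u(\tau)$, $\tau\in I$, are good and pairwise distinct up to sign, and that $\kappa_{\mathbf R}$ has non-negative $\tau$-weight for all $\tau\in I$. Then only finitely many $y\in X(k)$ not lying over $Z$ are such that $\LL_y$ has type $\mathbf R$.
\end{theorem}

\begin{proof}
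By (H3), we may twist $\LL$ and the $R_i$ by a character of $G_k$ so that $\LL$ is de Rham. This does not change $\kappa_{\mathbf R}$. Assume by contradiction that there are infinitely many such points. As $X(k)$ is compact, an infinite set $\mathcal S$ of them lies in a polydisc $\mathbb D$ as in (H4). With the notation of Section \ref{sec:padic}, consider the product of period maps
\[\Phi\colon\prod_{\tau\in I}\mathbb D^\tau\longrightarrow\prod_{\tau\in I}\mathrm{Flag}_\tau(D).\]
We embed $\mathcal S$ in its source by $y\mapsto(\tau y)_\tau$.

\begin{claim}
The set $\Phi(\mathcal S)$ lies in a closed subvariety $W$ of codimension greater than $N(3g-3)$.
\end{claim}

Fix $y_1\in\mathcal S$. The filtration of type $\mathbf R$ on $\LL_{y_1}$ gives a flag in $D$. Let $U$ be the unipotent radical of its stabilizer, and let $F_\tau=\Phi_\tau(\tau y_1)$. Any other $y\in\mathcal S$ gives a flag whose graded pieces, with all their filtrations, are isomorphic to those for $y_1$. After acting by one element of $\GL(D)$, we may assume that the two flags agree, and that each $\Phi_\tau(\tau y)$ induces the same filtration as $F_\tau$ on the graded pieces. By choosing splittings, we see that $\Phi_\tau(\tau y)\in U\cdot F_\tau$. So we take for $W$ the closure of $\GL(D)\cdot\prod_\tau(U\cdot F_\tau)$.

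To bound its codimension, fix $\tau$ and choose a basis of $D$ splitting both the flag and $F_\tau$. Let the $i$-th vector have weight $n_i$ and lie in the block $b(i)\in\{1,\dots,r\}$. The codimension of $U\cdot F_\tau$ is the cardinality of
\[\mathcal R=\{(i,j)\mid n_i<n_j,\ b(i)\geq b(j)\}.\]
The $\tau$-weight of $\kappa_{\mathbf R}$ is $\sum_{b(i)<b(j)}(n_i-n_j)$. As it is non-negative,
\[\sum_{\mathcal R}(n_j-n_i)\geq\frac12\sum_{n_i<n_j}(n_j-n_i)=\frac{d^2}4\,\E|\Delta|.\]
On the other hand, $\sum_{\mathcal R}(n_j-n_i)^2\leq\frac{d^2}2\,\E\Delta^2$. By the Cauchy--Schwarz inequality and Theorem \ref{thm:weights}(2),
\[|\mathcal R|\geq\frac{d^2}8\,\frac{(\E|\Delta|)^2}{\E\Delta^2}\geq\eta d^2,\qquad\text{where }\eta\gg(\log p)^{-6}.\]
Hence $\operatorname{codim}W\geq(N\eta-1)d^2$. Coloring only the loops of our graph shows that $d\geq(\frac{p-1}2)^g$. So for $p$ larger than an absolute constant, we have $N\eta\geq2$ and $\eta d^2/2>3g-3$. This proves the claim.

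Let $T\subset\prod_\tau X^\tau$ be an irreducible component of positive dimension of the Zariski closure of $\mathcal S$. Then $\mathcal S\cap T$ is dense in $T$. Each projection of $T$ contains infinitely many points $\tau y$. These do not lie over $Z$, because $Z$ is defined over $\Q$. By Propositions \ref{prop:Z} and \ref{prop:independence}, applied to a resolution, the flat bundles have joint differential Galois group $G=\PGL_d^{\,I}$ on the smooth locus $T^\circ$.

Let $\mathcal P\to T^\circ$ be the principal $G$-bundle of projective isomorphisms from the fibers of the $D_\tau(\LL)$ to $D$. Transporting the filtrations gives an equivariant algebraic map $\mathcal P\to\prod_\tau\mathrm{Flag}_\tau(D)$. Its restriction to a horizontal leaf is $\Phi$. By the claim, the preimage $\mathcal W$ of $W$ has dimension
\[\dim G+\dim T-\operatorname{codim}W<\dim G.\]

We apply the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem A]{BCFN}, in the following special case. Consider a flat principal bundle under a semisimple complex group $G$, with differential Galois group $G$, and a subvariety of it of dimension less than $\dim G$. Then any irreducible analytic germ contained in both this subvariety and a leaf projects into a proper algebraic subvariety of the base.

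We transfer this to the $\ell$-adic setting as in \cite[\S9]{LV}. The affinoid $T\cap\Phi^{-1}(W)$ contains $\mathcal S\cap T$ and has finitely many irreducible components. So one of them, say $C$, is Zariski dense in $T$. Choose a $\Ql$-point $t$ of $C\cap T^\circ$. Formal solutions of the connection at $t$ are the same in the $\ell$-adic and complex settings. Thus the formal germ of $T\cap\Phi^{-1}(W)$ at $t$ is the completion of the projection of the intersection of $\mathcal W$ with a complex leaf. This complex germ has finitely many branches, and each lies in a proper subvariety of $T$. So some non-zero regular function near $t$ vanishes on the formal germ, and therefore on $C$. This contradicts the density of $C$.
\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be given by Proposition \ref{prop:Z}. Let $x\in\Sel(\Mp_g,K,S)$, with section $s$. All finite sets below are independent of $x$.

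\textbf{Step 1: lifting to $X$.} The cover $X\to\Mp_g$ spreads out to a finite \'etale cover away from finitely many places. The section $s$ defines a homomorphism from $G_{KK_0}$ to its deck group. As the $x_v$ are integral outside $S$, this homomorphism is unramified outside a fixed finite set. By the Hermite--Minkowski theorem, it is trivial on $G_L$ for a number field $L\supset KK_0$ independent of $x$. So $s|_{G_L}$ is a section of $\pi_1(X_L)$. At each finite place $v'$ of $L$, lying over $v$, it is the section of a point $y_{v'}\in X(L_{v'})$ over $x_v$. Let $R$ be the representation $s^*\LL$ of $G_L$. Its restriction to $G_{L_{v'}}$ is $\LL_{y_{v'}}$.

\textbf{Step 2: finitely many types.} By Lemma \ref{lem:cover}(3), $R$ is unramified and pure of weight $0$ outside a fixed finite set. Its coefficients lie in a fixed finite extension of $\Q_\ell$. By Faltings' lemma (see \cite[Lemma 2.3]{LV}), its semisimplification is determined by the traces of Frobenius at a fixed finite set of good places. Each of these traces depends only on the reduction of $y_{v'}$, which takes finitely many values. So the ordered list $\mathbf R$ of Jordan--H\"older factors of $R$ belongs to a finite set.

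\textbf{Step 3: choice of a place.} Fix $\mathbf R$. The character $\kappa_{\mathbf R}$ is a subquotient of an exterior power of $\End R$. So it is de Rham and pure of weight $0$, and it comes from an algebraic Hecke character of weight $0$ \cite[Chapter III]{Ser}. Consequently, if two embeddings of $L$ are complex conjugate on the largest CM subfield of $L$, then the weights of $\kappa_{\mathbf R}$ at them are opposite. Their residues $u$ are opposite as well.

In case (1), let $\mathcal E$ be the set of all embeddings $L\to\Ql$. It is stable under complex conjugation. In case (2), fix $v\mid\ell$, and let $\mathcal E$ be the set of embeddings inducing $v$ on $K$. Let $\tau_0$ be an embedding of $K$ inducing $v$. As $K$ has no CM subfield, some element of $\Gal(\Qb/\tau_0K)$ acts as complex conjugation on all CM fields. It permutes the extensions of $\tau_0$ to $L$.

In both cases, $\mathcal E$ therefore has a permutation which changes the signs of $u$ and of the weight of $\kappa_{\mathbf R}$. Moreover, $u$ is equidistributed in $\F_p^\times$ on $\mathcal E$; in case (2) this uses $K\cap\Q(\mu_p)=\Q$. Call $\tau$ \emph{useful} if $u(\tau)$ is good and $\kappa_{\mathbf R}$ has non-negative $\tau$-weight. Then at least a quarter of the elements of $\mathcal E$ are useful.

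The set $\mathcal E$ is a disjoint union of sets $\Hom_{\Q_\ell}(L_{v'},\Ql)$. On each of them, $u$ is equidistributed among $f=[\Q_\ell(\mu_p):\Q_\ell]$ values. So for some place $v'$ depending only on $\mathbf R$, which lies over $v$ in case (2), the useful embeddings of $L_{v'}$ realize at least $f/4$ values of $u$. At least $f/8\geq(\log p)^7/8$ of these are pairwise distinct up to sign.

\textbf{Step 4: conclusion.} Apply Theorem \ref{thm:local} to $k=L_{v'}$ and to the restriction of $\mathbf R$. The point $y_{v'}$ lies over $Z$, or in a finite set depending only on $\mathbf R$. Taking the images in $\Mb_g$ of these sets, for the finitely many lists $\mathbf R$, gives the sets $F_v$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Curves with thicknesses divisible by \texorpdfstring{$p$}{p}}

\begin{proof}[Proof of Corollary \ref{cor:lang}]
We may assume that $S$ contains the places above $p$. The thicknesses of a curve are the valuations of local equations of the branches of the boundary. So a curve as in the statement defines an $S$-integral point of $\Mp_g$, and hence an element of $\Sel(\Mp_g,K,S)$. Apply Theorem \ref{thm:main}(1) with $\ell=p$. The maps $\Mb_g(K)\to\Mb_g(K_v)$ are injective, so only finitely many points outside $Z$ occur.
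\end{proof}

The same proof shows that any projective variety which is finite \'etale over $\Mp_g$, such as $X$, has over every number field only finitely many rational points not lying over $Z$.

\subsection{Sections of the moduli space of smooth curves}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Let $\ell$ be the residue characteristic of $v$. The primes modulo which $\ell$ has order at most $m$ divide $\prod_{j\leq m}(\ell^j-1)$, so there are at most $m^2\log_2\ell$ of them. Hence there is a prime $p\geq p_0$, different from $\ell$ and unramified in $K$, modulo which $\ell$ has order at least $(\log p)^7$. We have $K\cap\Q(\mu_p)=\Q$. Add the places above $p$ to $S$. The inclusion $\mathcal M_g\subset\Mp_g$ then sends $\Sel(\mathcal M_g,K,S)$ into $\Sel(\Mp_g,K,S)$. By Theorem \ref{thm:main}(2), its image at $v$ lies in the union of $Z$ and a finite set.
\end{proof}

\end{document}
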